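\documentclass[a4paper,11pt,DIV=14,parskip=half-,abstract=true]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Volume Growth and Asymptotic Cones of Ricci Shrinkers with Bounded Scalar Curvature}
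\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that on every complete non-compact Ricci shrinker with bounded scalar curvature, the volume of a large ball of radius $r$ is comparable to $r^k$ for an integer $k$. We also show that such a shrinker has a unique tangent cone at infinity, of dimension $k$. This removes a local compactness hypothesis from a theorem of Li and Zhang. The same method shows that the volume of a closed Ricci flow with Type~I scalar curvature is comparable to $(T-t)^{(n-k)/2}$ for an integer $k$. The results hold in all dimensions and require no bound on the full curvature tensor.
\end{abstract}

\section{Introduction and Main Results}

\subsection{Ricci Shrinkers}

A \emph{Ricci shrinker} is a complete connected Riemannian manifold $(M^n,g)$, $n\ge2$, together with a function $f$ such that
\[
\Ric+\nabla^2f=\tfrac12g,\qquad R+|\nabla f|^2=f.
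\]
Let $M$ be non-compact and let $p$ be a minimum point of $f$. By Cao--Zhou \cite{CZ}, $f$ is asymptotic to $d^2(p,\cdot)/4$ and $\Vol B_g(p,r)\le Cr^n$. By Munteanu--Wang \cite{MW1}, the volume grows at least linearly. The cylinders $S^{n-k}\times\R^k$ and Euclidean space realise the growth orders $1,\dots,n-2$ and $n$, and one would like to know whether any other behaviour can occur. Our first result says that it cannot if the scalar curvature is bounded.

\begin{theorem}[Integer Volume Growth]\label{thm.volume}
Let $(M^n,g,f)$ be a non-compact Ricci shrinker with bounded scalar curvature. Then there are an integer $k\in\{1,\dots,n\}$, $k\neq n-1$, and a constant $C$ such that
\[
C^{-1}r^k\le\Vol B_g(p,r)\le Cr^k\qquad\text{for all }r\ge1.
\]
\end{theorem}

The integer $k$ is the dimension of the shrinker as seen from far away.

\begin{theorem}[Unique Asymptotic Cone]\label{thm.cone}
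In the situation of Theorem~\ref{thm.volume}, the spaces $(M,\lambda^{-2}g,p)$ converge as $\lambda\to\infty$, in the pointed Gromov--Hausdorff sense, to a proper length space $(X,d,o)$. The unit ball around $o$ has positive and finite $k$-dimensional Hausdorff measure.
\end{theorem}

Let us describe what was known. S.~Zhang \cite{ZS} showed that $R\ge a$ forces $\Vol B_g(p,r)\le Cr^{n-2a}$, and Chow--Lu--Yang \cite{CLY} characterised Euclidean volume growth in terms of the average scalar curvature. Neither result singles out integer exponents. If $R$ is \emph{constant}, then $f$ is isoparametric, and integrality follows from the work of Fern\'andez-L\'opez and Garc\'ia-R\'io \cite{FG}. Munteanu--Wang found a smooth asymptotic cone when the Ricci curvature tends to zero \cite{MW2}, and studied the ends of four-dimensional shrinkers with bounded scalar curvature \cite{MW3}.

The closest work is that of Y.~Li and J.~Zhang \cite{LZ1,LZ2}. For \emph{K\"ahler} shrinkers, they obtain volume estimates and prove that the scalar curvature is bounded and the tangent cone at infinity is unique. For general shrinkers with bounded scalar curvature, they prove existence and uniqueness of this cone under the additional hypothesis that the time-zero slice of the induced flow is locally compact \cite[Theorem~1.6]{LZ1}. In the K\"ahler case they verify the hypothesis through H\"older estimates for K\"ahler potentials. Here it follows from Proposition~\ref{prop.distance}, which needs no complex structure.

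\begin{remark}
Under the same local compactness hypothesis, it is shown in \cite[Section~5]{LZ2} that the limit is a metric cone. Hence the space $X$ in Theorem~\ref{thm.cone} is a metric cone. We do not use this fact.
\end{remark}

\subsection{Finite Time Singularities}

Large distances on a shrinker correspond to times close to the singular time of its flow. Theorem~\ref{thm.volume} therefore has a counterpart for closed manifolds.

\begin{theorem}[Rate of Volume Collapse]\label{thm.closed}
Let $(M^n,g(t))_{t\in[0,T)}$, $T<\infty$, $n\geq 2$, be a Ricci flow on a closed connected manifold with $\sup\,(T-t)R<\infty$. Then there are an integer $k\in\{0,\dots,n\}$, $k\ne n-1$, and a constant $C$ such that
\[
C^{-1}(T-t)^{\frac{n-k}2}\le\Vol(M,g(t))\le C(T-t)^{\frac{n-k}2}\qquad\text{for all }t\in[0,T).
\]
\end{theorem}

Along a K\"ahler--Ricci flow, the hypothesis always holds by Jian--Song \cite{JS}, and the volume is a polynomial in $t$ for cohomological reasons. In general there is no such formula. Under a Type~I bound on the full curvature tensor, Enders--M\"uller--Topping \cite{EMT} proved that the volume of the singular set tends to zero. Under the same bound, the $L^1$ curvature estimate of Gianniotis--Leskas \cite{GL} shows that a total volume which tends to zero is $O(T-t)$.

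Our starting point is the mechanism by which Buzano and Di~Matteo \cite{BDM} study Type~I points. A Type~I bound on $R$ along a worldline makes it a curve of $H$-centers of a conjugate heat kernel based at the singular time. Rigidity of self-similar limits then yields information at the original point. We apply this to all worldlines at once, which turns volume into the covering number of a metric space built from heat kernels (Section~\ref{sec.heat}).

Two difficulties remain. Limits can be singular and can have many different shapes, and small errors can accumulate over infinitely many scales. Section~\ref{sec.limits} provides the dichotomy that reduces everything to limits in which \emph{every} point is self-similar. In Section~\ref{sec.neck}, we bound the accumulated error by the drop of the entropy. Estimates of this kind go back to Naber--Valtorta \cite{NV} and Cheeger--Jiang--Naber \cite{CJN}. Gianniotis \cite{G1,G2} developed them for Ricci flows with a Type~I bound on the full curvature tensor. We give a direct proof which only needs the scalar curvature bound. Theorems~\ref{thm.volume} and~\ref{thm.closed} are proved in Section~\ref{sec.volume}, and Theorem~\ref{thm.cone} in Section~\ref{sec.cone}.

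\section{Heat Kernels along Worldlines}\label{sec.heat}

A shrinker has $R\ge0$ by \cite{Chen}. It induces the Ricci flow $g(t)=|t|\Psi_t^*g$, $t<0$, where $\Psi_t$ is generated by $\nabla f/|t|$ and $\Psi_{-1}=\mathrm{id}$. From now on we fix either the flow of a shrinker as in Theorem~\ref{thm.volume}, or a flow as in Theorem~\ref{thm.closed}, translated so that it ends at time $0$.

\begin{definition}[Models]
A \emph{model} is a flow $\lambda^{-2}g(t_0+\lambda^2t)$, $t\in(-T,0)$, with $\lambda>0$. In the shrinker case, $t_0\le0$ and $T=\infty$. In the closed case, $t_0=0$ and $\lambda^2T$ is half of the lifespan of the given flow. The model is \emph{singular} if $t_0=0$ and \emph{smooth} if $t_0<0$.
\end{definition}

We write $\tau=|t|$, $\Box=\partial_t-\Delta$ and $\Box^*=-\partial_t-\Delta+R$. For $s<t<0$, let
\[
d\nu_{x,t;s}=K(x,t;\cdot,s)\,dV_s=(4\pi(t-s))^{-\frac n2}e^{-b}\,dV_s,\qquad \N_{x,t}(t-s)=\int b\,d\nu_{x,t;s}-\frac n2
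\]
be the conjugate heat kernel measure and its Nash entropy. Set $\K_{s,t}\varphi(x)=\int\varphi\,d\nu_{x,t;s}$. There is a constant $A$ such that all models satisfy $-A/T\le R\le A/\tau$ and $-A\le\N\le0$, see \cite{Per,LW2}. Unless indicated otherwise, the constants $C,c$ in this section depend only on $n$ and $A$. We only consider times and squared radii that are small compared to $T$.

We use the following results. For closed flows they are due to Perelman \cite{Per}, Q.~Zhang \cite{ZQ}, Hein--Naber \cite{HN} and Bamler \cite{Bam1}. Li--Wang \cite{LW1,LW2} proved them for flows induced by shrinkers, with no curvature assumption.

\begin{theorem}[Heat Kernel Estimates]\label{thm.facts}
On every model, the following hold for $s<t<0$ and $\nu=\nu_{x,t;s}$.
\begin{enumerate}[i)]
\item We have $|\nabla\K_{s,t}\varphi|\le\K_{s,t}|\nabla\varphi|$, so the $W_1$-distance between two conjugate heat kernel measures is non-decreasing in time. Moreover $2(t-s)|\nabla\K_{s,t}\varphi|^2\le\K_{s,t}(\varphi^2)$ and $\|\K_{s,t}\varphi\|_{L^1}\le C\|\varphi\|_{L^1}$. If $0<\varphi\le B$, then $\sqrt{\log(B/\K_{s,t}\varphi)}$ is $(2\sqrt{t-s})^{-1}$-Lipschitz.
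\item If $\int\varphi^2d\nu=1$, then $\int\varphi^2\log\varphi^2\,d\nu\le4(t-s)\int|\nabla\varphi|^2d\nu$. If $\int\varphi\,d\nu=0$, then $\int\varphi^2d\nu\le2(t-s)\int|\nabla\varphi|^2d\nu$.
\item We have $(t-s)(2\Delta b-|\nabla b|^2+R)+b-n\le0$, and $b$ is at most the reduced length from $(x,t)$.
\item There is a point $z$ with $\int d_s^2(z,\cdot)\,d\nu\le C(t-s)$ and $b\ge\frac{d_s^2(z,\cdot)}{C(t-s)}-C$.
\item If $r^2\le\tau$, then $cr^n\le\Vol B_t(x,r)\le Cr^n$.
\item For $s<t'\le t$,
\[
|\N_{x,t}(t-s)-\N_{y,t}(t-s)|\le\frac{C\,d_{W_1}(\nu_{x,t;t'},\nu_{y,t;t'})}{\sqrt{t'-s}}+\frac n2\log\frac{t-s}{t'-s}.
\]
\item $\N_{x,t}$ is non-increasing. There is $\eps_n>0$ such that $\N_{x,t}(r^2)\ge-\eps_n$ implies $|\Rm|\le(\eps_nr)^{-2}$ on $B_t(x,\eps_nr)\times[t-(\eps_nr)^2,t]$.
\end{enumerate}
\end{theorem}

By v), if $r^2\le\tau$, then $B_t(x,Dr)$ is covered by $Ce^{CD}$ balls of radius $r$. Gaussian bounds therefore control all moments.

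On a shrinker flow, integrations by parts are justified by the cutoff functions $\chi(|t|\Psi_t^*f/\Lambda)$, $\Lambda\to\infty$, of \cite{LW1}. On compact time intervals their gradients, Laplacians and time derivatives are uniformly bounded, and the supports of these derivatives leave every compact set. The error terms vanish by the Gaussian bounds and by \eqref{eq.hardy} below.

The next lemma is the argument of \cite[Lemma~3.6]{BDM}, which builds on \cite{LW2,BB}. See also \cite{Hal}.

\begin{lemma}[Worldlines are $H$-centers]\label{lem.center}
In Theorem~\ref{thm.facts}~iv) one can take $z=x$. Consequently,
\begin{equation}\label{eq.monotone}
d_s(x,y)\le d_t(x,y)+C\sqrt{t-s}.
\end{equation}
As $t\nearrow0$, the measures $\nu_{x,t;s}$ converge smoothly to probability measures $\nu_{x;s}$.
\end{lemma}

\begin{proof}
Since $R(x,t')\le A/(t-t')$, the constant path shows that the reduced length from $(x,t)$ to $(x,s)$ is at most $A$. Thus $b(x)\le A$, and iv) gives $d_s(x,z)\le C\sqrt{t-s}$. Monotonicity of the $W_1$-distance now yields \eqref{eq.monotone}, as well as $d_{W_1}(\nu_{x,t;s},\nu_{x,t';s})\le C\sqrt{|t-t'|}$. So the limit exists. The convergence is smooth by the upper bound on $K$ and parabolic regularity.
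\end{proof}

We write $d\nu_x=d\nu_{x;t}=(4\pi\tau)^{-n/2}e^{-f_x}dV_t$ and
\[
S_x=\Ric+\nabla^2f_x-\frac g{2\tau},\qquad w_x=\tau(2\Delta f_x-|\nabla f_x|^2+R)+f_x-n.
\]
We also set $\N_x(\tau)=\int f_x\,d\nu_x-\frac n2$ and $\W_x(\tau)=\int w_x\,d\nu_x$. Statements ii) and vi) and the inequality $w_x\le0$ pass to the limit. With $K_x$ the density of $\nu_x$, we have the standard identities
\begin{equation}\label{eq.identities}
\Box(\tau f_x)=-w_x-\tfrac n2,\quad \nabla w_x=2\tau\big(\dv S_x-S_x(\nabla f_x)\big),\quad \Box^*(w_xK_x)=-2\tau|S_x|^2K_x.
\end{equation}

The following is a version of the space-time distance of Fang--Li \cite{FL}.

\begin{definition}
We set $\delta(x,y)=\inf\{r>0: d_{W_1}(\nu_{x;-r^2},\nu_{y;-r^2})\le r\}$, truncated at $\sqrt T$. By monotonicity of the $W_1$-distance, this is a pseudometric on $M$. We denote its closed balls by $B(x,r)$.
\end{definition}

\begin{lemma}[Basic Estimates]\label{lem.basic}
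The pseudometric $\delta$ is continuous and uniformly doubling. Moreover,
\begin{gather}
\delta(x,y)\le d_t(x,y)+C\sqrt\tau,\qquad \delta(x,y)\le\Lambda\sqrt\tau\ \Rightarrow\ d_t(x,y)\le C(\Lambda)\sqrt\tau,\label{eq.delta}\\
\frac{d_t^2(x,\cdot)}{C\tau}-C\le f_x\le\frac{Cd_t^2(x,\cdot)}\tau+C,\label{eq.gauss}\\
\delta(x,y)\le\Lambda\sqrt\tau\ \Rightarrow\ f_y\ge(1-\theta)f_x-C(\theta,\Lambda)\quad\text{for all }\theta\in(0,1),\label{eq.change}\\
|\N_x(\tau)-\N_y(\tau)|\le C\delta(x,y)/\sqrt\tau.\label{eq.lipN}
\end{gather}
Finally, for $\alpha\in[0,1]$ and $d\omega=e^{-\alpha f_x}d\nu_x$,
\begin{equation}\label{eq.hardy}
\int|\nabla f_x|^2\varphi^2\,d\omega\le C\int\big(|\nabla\varphi|^2+\tau^{-1}\varphi^2\big)d\omega.
\end{equation}
\end{lemma}

\begin{proof}
We first show $d_{t/2}\le C(d_t+\sqrt\tau)$, following Bamler--Zhang \cite{BZ}. It suffices to treat $t=-1$ and a $g(-1)$-geodesic $\gamma$ of length at most $1$ starting at $x$. By Lemma~\ref{lem.center}, the function $\varphi=\K_{-1,-1/2}\mathbf 1_{B_{-1}(x,C)}$ is at least $\frac12$ on $\gamma$. It is $1$-Lipschitz and has bounded integral. So there are only boundedly many disjoint $g(-\frac12)$-balls of radius $\frac14$ centered on $\gamma$. As $\gamma$ is connected, the claim follows.

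Lemma~\ref{lem.center} gives $|d_{W_1}(\nu_{x;t},\nu_{y;t})-d_t(x,y)|\le C\sqrt\tau$. Together with the claim, this proves \eqref{eq.delta}. Continuity and doubling follow from \eqref{eq.delta} and v), and \eqref{eq.lipN} follows from vi).

The lower bound in \eqref{eq.gauss} is Lemma~\ref{lem.center}. Now fix a point $z$, and let $B=C\tau^{-n/2}$ bound $K(\cdot,\cdot;z,t)$ on $M\times[t/2,0)$. For $t'\in[t/4,0)$, the function $G=\sqrt{\log(B/K(\cdot,t';z,t))}$ is $\tau^{-1/2}$-Lipschitz for $g(t')$. It satisfies $G(z)\le C$ and
\[
K_y(z,t)=B\int e^{-G^2}d\nu_{y;t'}\qquad\text{for all }y.
\]
Hence $f_x(z,t)\le(G(x)+C)^2+C$. Taking $t'=t/4$ gives the upper bound in \eqref{eq.gauss}. Next, $G^2\ge(1-\theta)G(x)^2-d_{t'}^2(x,\cdot)/(\theta\tau)$. If $|t'|=c\theta\tau$, then $\exp(d_{t'}^2(x,\cdot)/(\theta\tau))$ has $\nu_{y;t'}$-integral at most $C(\theta,\Lambda)$. Thus $f_y(z,t)\ge(1-\theta)G(x)^2-C(\theta,\Lambda)$. This gives \eqref{eq.change} with $2\theta$ in place of $\theta$. (Compare \cite[Section~8]{Bam3}.)

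Multiplying $w_x\le0$ by $\varphi^2/\tau$ and integrating by parts, we find
\[
\int\Big((1+2\alpha)|\nabla f_x|^2+R+\frac{f_x-n}\tau\Big)\varphi^2\,d\omega\le4\int|\varphi||\nabla\varphi||\nabla f_x|\,d\omega.
\]
Since $\tau R$ and $f_x$ are bounded below, \eqref{eq.hardy} follows.
\end{proof}

The next lemma is a form of \cite[Proposition~7.1]{Bam3}.

\begin{lemma}[Entropy Pinching]\label{lem.entropy}
$\N_x$ is non-increasing, and for $0<\tau'\le\tau/2$ we have
\begin{gather}
\int_{-\tau}^{-\tau'}|t|\int|S_x|^2d\nu_x\,dt\le\N_x(\tau')-\N_x(2\tau),\label{eq.pinchS}\\
\int|w_x-\N_x(\tau')|\,d\nu_{x;-\tau}\le4\big(\N_x(\tau')-\N_x(2\tau)\big)+C\sqrt{\tau'/\tau}.\label{eq.pinchw}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq.identities}, we have $\frac d{dt}\W_x=2\tau\int|S_x|^2d\nu_x$, and $\N_x(\tau)$ is the mean of $\W_x$ over $(0,\tau)$. Hence $\N_x$ is monotone and $2\N_x(2\tau)-\N_x(\tau)\le\W_x(\tau)\le\N_x(\tau)$. This gives \eqref{eq.pinchS}.

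Let $\eta=\N_x(\tau')$, and let $\varphi$ solve the heat equation from time $-\tau$ with $|\varphi|\le1$. By \eqref{eq.identities}, the integral $\int\varphi(w_x-\eta)d\nu_x$ changes by at most $\W_x(\tau')-\W_x(\tau)$ between the times $-\tau$ and $-\tau'$. At time $-\tau'$ write $\varphi=\varphi(x)+\tilde\varphi$, where $|\nabla\tilde\varphi|\le\tau^{-1/2}$. The constant contributes at most $|\W_x(\tau')-\eta|$. The remainder contributes
\[
\int\Big(\tilde\varphi\big(\tau'(|\nabla f_x|^2+R)+f_x-n-\eta\big)-2\tau'\ip{\nabla\tilde\varphi}{\nabla f_x}\Big)d\nu_x,
\]
which is $O(\sqrt{\tau'/\tau})$ by \eqref{eq.gauss} and \eqref{eq.hardy}. Taking the supremum over the initial values of $\varphi$ proves \eqref{eq.pinchw}.
\end{proof}

\begin{lemma}[Solutions of Quadratic Growth]\label{lem.caloric}
Let $|\varphi|\le\Lambda(1+d_s(x,\cdot))^2$ and $v(\cdot,t)=\K_{s,t}\varphi$, and put $v(z,0)=\int\varphi\,d\nu_{z;s}$. The following hold, with constants that also depend on $s$ and $\Lambda$.
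\begin{enumerate}[i)]
\item $|v|\le C(1+d_s(x,\cdot))^2$, and the same bound holds for $|\nabla v|$ when $t\ge3s/4$.
\item On $B(x,D)$, we have $|v(\cdot,t)-v(\cdot,0)|\le C(D)\sqrt\tau$, and $v(\cdot,0)$ is $C(D)$-Lipschitz for $\delta$.
\item For two such solutions, $\frac d{dt}\int\ip{\nabla v}{\nabla v'}d\nu_z=-2\int\ip{\nabla^2v}{\nabla^2v'}d\nu_z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part i) follows from Lemma~\ref{lem.center} and Theorem~\ref{thm.facts}~i). The first claim in ii) follows from i), \eqref{eq.monotone} and the formula $v(z,0)=\int v(\cdot,t)\,d\nu_{z;t}$. For the second, if $\delta(y,z)\le r$, compare $v(y,\cdot)$ and $v(z,\cdot)$ at time $-r^2$. Part iii) is Bochner's formula $\Box\ip{\nabla v}{\nabla v'}=-2\ip{\nabla^2v}{\nabla^2v'}$.
\end{proof}

We need Bamler's structure theory only for the following statement.

\begin{lemma}[Regular Points]\label{lem.regular}
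There is $r_0>0$ such that for every model with $T\ge10$ and every $x$, there are $t\in[-2,-1]$ and $y\in B_t(x,1/r_0)$ with $\N_{y,t}(r_0^2)\ge-\eps_n/2$.
\end{lemma}

\begin{proof}
Take counterexamples $x_i$ with $r_0=r_i\to0$. By \cite{Bam2,Bam3}, and by \cite{LW2} for shrinkers, the flows based at $(x_i,-\frac12)$ subconverge to a metric flow with a dense regular part, on which the metrics and the conjugate heat kernels converge smoothly. So there are points $(y_i,t)$, $t\in(-2,-1)$, with $K(x_i,-\frac12;y_i,t)$ bounded below and with uniformly bounded geometry on parabolic neighbourhoods of a fixed size. By Lemma~\ref{lem.center}, $d_t(x_i,y_i)$ is bounded. At scale $r_i$, the kernels based at $(y_i,t)$ converge to the Euclidean one, with uniform Gaussian upper bounds. Hence $\N_{y_i,t}(r_i^2)\to0$, a contradiction.
\end{proof}

\section{Self-Similar Limits}\label{sec.limits}

Consider pointed models $(M_i,g_i(t),x_i)$ with $T_i\to\infty$. By Lemmas~\ref{lem.basic} and~\ref{lem.entropy}, after passing to a subsequence, $(M_i,\delta,x_i)$ converges in the pointed Gromov--Hausdorff sense to a proper space $(Z,\delta,x)$, and the entropies converge to a continuous function $\N_z(\tau)$ on $Z\times(0,\infty)$. We then call the sequence \emph{convergent}. The space $Z$ is connected, because limits of $g_i(-1)$-geodesics are connected sets.

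\begin{definition}[Spine]
The \emph{spine} $P\subseteq Z$ is the set of points $z$ for which $\N_z$ is constant. The sequence is \emph{cylindrical} if $P=Z$.
\end{definition}

By \eqref{eq.lipN}, the number $\eta=\lim_{\tau\to\infty}\N_z(\tau)$ does not depend on $z$. We call it the \emph{entropy} of the sequence. Thus $\N\ge\eta$, and $P=\{z:\N_z\equiv\eta\}$ is closed.

We use the following conventions. We mostly drop the index $i$, and a point $z\in Z$ also stands for a chosen sequence $z_i\to z$. A sequence of points $z_i$ is \emph{bounded} if $\delta(x_i,z_i)$ is bounded. At times $t_i\to t<0$, bounds and convergence in $L^p_\loc$ refer to the balls $B_{t_i}(x_i,D)$ with $D$ fixed. On these balls, each $\nu_z$ is comparable to the volume measure. A sequence of vector fields $Y$ is \emph{almost parallel} if $Y$ is bounded in $L^2_\loc$ and $\nabla Y\to0$ in $L^2_\loc$.

\begin{lemma}\label{lem.constant}
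If $\varphi$ is bounded in $L^2_\loc$ and $\nabla\varphi\to0$ in $L^2_\loc$, then a subsequence converges in $L^2_\loc$ to a constant. In particular, inner products of almost parallel fields subconverge to constants in $L^1_\loc$.
\end{lemma}

\begin{proof}
Apply the Poincar\'e inequality for $\nu_x$ to $\chi\arctan\varphi$, where $\chi$ cuts off at larger and larger distances. This gives local convergence in measure to a constant. The logarithmic Sobolev inequality for $\chi\varphi$ shows that $\varphi^2$ is locally uniformly integrable. For the last claim, take $\varphi=|Y\pm Y'|$.
\end{proof}

For the rest of this section, assume $x\in P$. Fix a countable dense set $P_0\subseteq P$ containing $x$ and any finitely many prescribed points of $P$. By Lemma~\ref{lem.entropy}, for $y\in P$ and every compact interval $J\subset(-\infty,0)$,
\begin{equation}\label{eq.selfsimilar}
\int_J\int|S_y|^2d\nu_y\,dt\to0,\qquad\sup_J\int|w_y-\eta|\,d\nu_y\to0.
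\end{equation}
We call times $t_i\to t<0$ \emph{good} if $\int|S_y|^2d\nu_{y;t_i}\to0$ for all $y\in P_0$. By Chebyshev's inequality and a diagonal argument, good times can be chosen, along a subsequence, in any subsets of $J$ whose measures are bounded below. They can also be chosen with any prescribed limit $t$.

As in \cite[Section~10]{Bam3}, differences of potentials are almost linear. The main point of the next proposition is part iii), which says that all of $Z$ is invariant in the resulting directions.

\begin{proposition}[Structure of the Spine]\label{prop.spine}
After passing to a subsequence, there are an integer $k\in\{0,\dots,n\}$, smooth maps $h:M_i\times(-T_i,0)\to\R^k$ of uniformly quadratic growth, and locally Lipschitz maps $u:Z\to\R^k$ and $q:Z\to[0,\infty)$, with the following properties.
\begin{enumerate}[i)]
\item We have $\int h\,d\nu_{z;t}\to u(z)$, and $h(\cdot,t)-\K_{s,t}h(\cdot,s)\to0$ in $L^2_\loc$, both locally uniformly in $t$. At good times, the fields $\nabla h^l$ are almost parallel, their Gram matrix tends to the identity, and $2\tau\nabla(f_x-f_y)-u(y)\cdot\nabla h\to0$ in $L^2_\loc$ for $y\in P_0$.
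\item The map $(u,q)$ is proper, $u(x)=0$ and $P=\{q=0\}$. The map $u:P\to\R^k$ is an $L$-bi-Lipschitz homeomorphism, where $L=L(n,A)$. For $y,z\in P_0$, we have $4\tau\int(f_y-f_z)\,d\nu_z\to|u(y)-u(z)|^2$, locally uniformly in $t$.
\item Let $F:Z\to\R$ be continuous and locally constant on $Z\setminus P$. For all $z\in Z$ and $\xi\in\R^k$, there is $z'\in Z$ with $u(z')=\xi$ and $q(z')=q(z)$. If $q(z)>0$, we can also arrange $F(z')=F(z)$.
\end{enumerate}
\end{proposition}

We call $k$ the \emph{rank} of the sequence. It is the dimension of $P$, so it is defined whenever $P\neq\emptyset$.

\begin{proof}
\textbf{Step 1: Squared distance functions.} For $y\in P_0$, let $a_y=4\tau(f_y-\eta)-2n\tau$. By \eqref{eq.identities}, $\Box a_y=-4(w_y-\eta)$. So \eqref{eq.selfsimilar} shows that $a_y(\cdot,t)-\K_{s,t}a_y(\cdot,s)\to0$ in $L^1(\nu_y)$. Both terms have quadratic growth, so the difference also tends to zero in $L^2_\loc$ and in each $L^1(\nu_z)$. By Lemma~\ref{lem.caloric}, along a subsequence the limit
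\begin{equation}\label{eq.ell}
\ell_y(z):=\lim\int a_y\,d\nu_{z;t}=4\tau\Big(\lim\int(f_y-f_z)\,d\nu_{z;t}+\N_z(\tau)-\eta\Big)
\end{equation}
exists for all $z\in Z$, is locally Lipschitz in $z$, and is independent of $t$. By \eqref{eq.gauss}, the integral of $a_y$ lies between $C^{-1}d_t^2(y,z)-C\tau$ and $Cd_t^2(y,z)+C\tau$. Using \eqref{eq.delta}, once with $\tau\to0$ and once with $\tau\searrow\delta^2(y,z)$, we obtain
\begin{equation}\label{eq.elldelta}
C^{-1}\delta^2(y,z)\le\ell_y(z)\le C\delta^2(y,z).
\end{equation}

\textbf{Step 2: Linear functions.} Set $h_y=\frac12(a_x-a_y+\ell_y(x))$ and $u_y=\frac12(\ell_x-\ell_y+\ell_y(x))$. We work at good times. Since $\nabla^2h_y=2\tau(S_x-S_y)$, the field $\nabla h_y=2\tau\nabla(f_x-f_y)$ is almost parallel; its $L^2_\loc$ bound comes from \eqref{eq.hardy}. With $\Delta_x=\Delta-\ip{\nabla f_x}{\nabla\,\cdot\,}$, we compute
\[
2\tau(w_x-w_y)=2\tau\Delta_xh_y+h_y+\tfrac12\big(|\nabla h_y|^2-\ell_y(x)\big).
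\]
The left-hand side tends to zero in $L^1_\loc$, and $|\nabla h_y|^2$ subconverges to a constant. Integrate against $\chi\,d\nu_x$, with $\chi$ cutting off at larger and larger distances, and use $\int h_y\,d\nu_x\to0$. This identifies the constant, and we find
\begin{equation}\label{eq.eigen}
|\nabla h_y|^2\to\ell_y(x),\qquad 2\tau\Delta_xh_y+h_y\to0\qquad\text{in }L^1_\loc.
\end{equation}
Replacing $x$ by $z\in P_0$ gives $|\nabla h_y-\nabla h_z|^2\to\ell_y(z)=\ell_z(y)$. Hence $\ip{\nabla h_y}{\nabla h_z}\to u_y(z)$.

The kernel $u_y(z)$ on $P_0\times P_0$ is therefore positive semidefinite, of some rank $k\le n$. Choose finite linear combinations $h^1,\dots,h^k$ of the $h_y$ which are orthonormal for this kernel. Let $u^1,\dots,u^k$ be the same combinations of the $u_y$. Then i) holds, and $\ell_y(z)=|u(y)-u(z)|^2$ on $P_0\times P_0$. By \eqref{eq.elldelta}, $u|_P$ is a bi-Lipschitz embedding.

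\textbf{Step 3: The function $q$.} Put $q=\ell_x-|u|^2$. It vanishes on $P$, and $(u,q)$ is proper by \eqref{eq.elldelta}. Testing \eqref{eq.eigen} with $\chi\zeta(h)$, where $\zeta\in C_c^\infty(\R^k)$, shows that every limit $m$ of the measures $h_*\nu_x$ satisfies $2\tau\int\partial_l\zeta\,dm=\int\xi^l\zeta\,dm(\xi)$. So $m$ is the centered Gaussian with covariance $2\tau I$. For $\lambda\in\R^k$ and $\varphi=\min\{\lambda\cdot h,D\}$, Jensen's inequality gives
\[
\int(f_x-f_z)\,d\nu_z\ge\int\varphi\,d\nu_z-\log\int e^\varphi d\nu_x.
\]
As $i\to\infty$ and then $D\to\infty$, the right-hand side tends to $\lambda\cdot u(z)-\tau|\lambda|^2$. With $\lambda=u(z)/2\tau$, formula \eqref{eq.ell} yields $q(z)\ge4\tau(\N_z(\tau)-\eta)$ for every $\tau$. Hence $q\ge0$ and $\{q=0\}=P$. This proves ii), except for surjectivity, which will follow from iii).

\textbf{Step 4: Translations.} Let $\hat q=a_x-|h|^2$. At good times, \eqref{eq.eigen} and $\Delta h\to0$ give $2\tau\ip{\nabla f_x}{\nabla h^l}-h^l\to0$. Therefore
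\begin{equation}\label{eq.qinvariant}
\ip{\nabla\hat q}{\nabla h^l}\to0\qquad\text{in }L^1_\loc.
\end{equation}
Fix $z$, $\xi$ and a small $\eps>0$. If $q(z)=0$, replace $F$ by $0$. Otherwise assume $10\eps<q(z)$. Put $\xi_\theta=u(z)+\theta(\xi-u(z))$ for $\theta\in[0,1]$. Let $Z_1$ be the compact set of points at which $(u,q)$ is within distance $1$ of some $(\xi_\theta,q(z))$. Let $\chi\ge0$ be a compactly supported continuous function on $Z$ which equals $1$ on the $1$-neighbourhood of $Z_1$.

Choose good times with $\tau$ small. Transfer $F$ and $\chi$ to $M_i$ by taking their values on a finite $\sqrt\tau$-net and using a Lipschitz partition of unity subordinate to $g_i(t_i)$-balls of radius $C\sqrt\tau$. This yields functions $\hat F,\hat\chi$ which are Lipschitz uniformly in $i$. By Step~1 and Lemma~\ref{lem.caloric}~ii), if $\tau$ is small enough, then on the support of $\hat\chi$ the map $(h,\hat q,\hat F)$ is $\eps$-close to $(u,q,F)$ outside a set of volume $o(1)$. For small $\tau$, we also have $\nabla\hat\chi=0$ near $Z_1$, and $\nabla\hat F=0$ near $Z_1\cap\{q\ge q(z)/2\}$.

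Let $\zeta\ge0$ be a smooth function which equals $1$ on $[0,\eps]$ and $0$ on $[2\eps,\infty)$. Set
\[
\Phi_\theta=\hat\chi\,\zeta(|h-\xi_\theta|)\,\zeta(|\hat q-q(z)|)\,\zeta(|\hat F-F(z)|),\qquad V=(\xi-u(z))\cdot\nabla h.
\]
Then $\partial_\theta\Phi_\theta+\ip{\nabla\Phi_\theta}V\to0$ in $L^1$, uniformly in $\theta$. Indeed, the terms containing $\nabla\hat\chi$ or $\nabla\hat F$ are supported on sets of volume $o(1)$. The term containing $\nabla\hat q$ is controlled by \eqref{eq.qinvariant}. The remaining terms cancel in the limit, since the Gram matrix of $\nabla h$ tends to the identity.

As $\dv V\to0$ in $L^2_\loc$, we conclude that $\int\Phi_1\,dV_{t_i}-\int\Phi_0\,dV_{t_i}\to0$. The second integral is bounded below, because $\Phi_0=1$ on most of $B_{t_i}(z_i,\sqrt\tau)$. So $\Phi_1$ is nonzero somewhere outside the exceptional set. In the limit, we get a point at which $(u,q,F)$ is $C\eps$-close to $(\xi,q(z),F(z))$. Letting $\eps\to0$ and using properness proves iii).
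\end{proof}

\begin{corollary}[Dichotomy]\label{cor.dichotomy}
Suppose that $\emptyset\ne P\neq Z$. Then $Z$ has positive $(k+1)$-dimensional Hausdorff measure, and every continuous function $F$ on $Z$ which is locally constant on $Z\setminus P$ is constant.
\end{corollary}

\begin{proof}
As $Z$ is connected, the image of the locally Lipschitz map $(u,q)$ contains $\R^k\times[0,q_0]$ for some $q_0>0$. This gives the first claim.

By connectedness, there are also points $z_j\notin P$ converging to some $x'\in P$. Given $y\in P$, choose $z_j'$ with $(u,q,F)(z_j')=(u(y),q(z_j),F(z_j))$. Then $z_j'\to y$ by ii), so $F(y)=F(x')$. Thus $F$ is constant on $P$. Every other level set of $F$ is open and closed, hence empty.
\end{proof}

\begin{lemma}[No Further Parallel Fields]\label{lem.parallel}
Suppose that the sequence is cylindrical. If $Y$ is almost parallel at good times, then along a subsequence $Y-\lambda\cdot\nabla h\to0$ in $L^2_\loc$ for some $\lambda\in\R^k$. Moreover, $k\neq n-1$.
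\end{lemma}

\begin{proof}
By Lemma~\ref{lem.constant}, we may assume that $\ip Y{\nabla h^l}\to0$ and that $|Y|$ tends to a constant $\beta$. We must show $\beta=0$. After a smooth truncation of its length, $Y$ is bounded. Then $\ip Y{\nabla(f_x-f_y)}\to0$ in $L^2_\loc$ for all $y\in P_0$.

Let $\varphi=\max_y(f_x-f_y)$, where $y$ runs over a finite subset of $P_0$. By \eqref{eq.gauss}, $\varphi\le C'$ on $B_{t_i}(x,1)$, with $C'$ independent of this subset. Take $D$ large, and take the subset $1$-dense in a sufficiently large ball of $Z$; here we use $P=Z$. Then \eqref{eq.gauss} also gives $\varphi\ge C'+1$ on $B_{t_i}(x,D+1)\setminus B_{t_i}(x,D)$.

Define $\zeta=\min\{1,(C'+1-\varphi)_+\}$ on $B_{t_i}(x,D+1)$, and extend it by zero. Then $\nabla\zeta$ is bounded in $L^2$ and $\ip{\nabla\zeta}Y\to0$ in $L^2$. Integrating by parts with respect to the volume measure, we obtain
\begin{align*}
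\int\zeta\,\nabla^2f_x(Y,Y)&=-\int\ip{\nabla f_x}{\ip{\nabla\zeta}YY+\zeta(\dv Y)Y+\zeta\nabla_YY}\to0,\\
\int\zeta\Ric(Y,Y)&=\int\ip{\nabla\zeta}{(\dv Y)Y-\nabla_YY}+\zeta\big((\dv Y)^2-\tr(\nabla Y\circ\nabla Y)\big)\to0.
\end{align*}
Since $S_x\to0$, it follows that $\int\zeta|Y|^2\to0$. So $\beta=0$.

If $k=n-1$, let $Y$ be the cross product of truncations of $\nabla h^1,\dots,\nabla h^{n-1}$. It is defined up to sign, it is almost parallel and orthogonal to each $\nabla h^l$, and $|Y|\to1$. The integrands above are even in $Y$, so the same argument gives a contradiction.
\end{proof}

We now replace $h$ by an exact solution of the heat equation. Define the \emph{chart} of the sequence by $v(\cdot,t)=\K_{-8,t}h(\cdot,-8)$, and abbreviate $v(y)=v(y,0)$.

\begin{lemma}[The Chart]\label{lem.chart}
The maps $v(\cdot,0)$ converge to $u$. For bounded $z_i$ and all $t\in[-4,0)$, the matrix $\int\ip{\nabla v^l}{\nabla v^m}d\nu_{z_i;t}$ tends to the identity, and $\int_{-4}^t\int|\nabla^2v|^2d\nu_{z_i}\,dt'\to0$. Moreover, for large $i$, the image under $v(\cdot,0)$ of some ball $B(x_i,D)$ contains a ball of $\R^k$.
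\end{lemma}

\begin{proof}
The first claim follows from Proposition~\ref{prop.spine}~i). By Lemma~\ref{lem.caloric}, every subinterval of $[-6,0)$ contains good times at which $\nabla^2v$ is bounded in $L^2_\loc$. At such times $v-h\to0$ in $L^2_\loc$, so integration by parts gives $\nabla v-\nabla h\to0$ in $L^2_\loc$. Hence the Gram matrix of $\nabla v$ tends to the identity in $L^1_\loc$ and, by the growth bound, in $L^1(\nu_{z_i})$. By Lemma~\ref{lem.caloric}~iii), its mean is monotone in time. This proves the second claim.

Applying $|\nabla v^l|^2\le\K_{s,t}|\nabla v^l|^2$ with $s\in[-4,-3]$ such a time, we find $|\nabla v^l|\le1+o(1)$ on bounded sets for $t\in[-2,-1]$. Therefore
\begin{equation}\label{eq.shift}
|v(\cdot,0)-v(\cdot,t)|\le C(n,A)+o(1)\qquad\text{on bounded sets, for }t\in[-2,-1].
\end{equation}

Let $(y_i,t_i)$ be given by Lemma~\ref{lem.regular}; we may decrease $r_0$. Choose good times $s_i\in[t_i-r_0^2,t_i-r_0^2/2]$ with $\int|\nabla^2v|^2d\nu_{x;s_i}\to0$. Set $\mathfrak n(y)=\N_{y,t_i}(t_i-s_i)$. This function is Lipschitz by Theorem~\ref{thm.facts}~vi), and $\mathfrak n(y_i)\ge-\eps_n/2$.

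Consider bounded points $y'$ with $\mathfrak n(y')\ge-\eps_n$. The geometry is uniformly bounded on a backward parabolic neighbourhood of $(y',t_i)$. By interior estimates, the Gram matrix of $\nabla v$ is equicontinuous there, so it tends to the identity at $(y',t_i)$.

Let $\nu'_t=\nu_{y',t_i;t}$, let $b$ be its potential at time $s_i$, and let $\varphi=\K_{s_i,t}b$. By Jensen's inequality, $\mathfrak n+\frac n2\le\varphi(\cdot,t_i)$, with equality at $y'$. Bochner's formula gives
\[
\ip{\nabla\varphi}{\nabla v^l}(y',t_i)=\int\Delta v^l\,d\nu'_{s_i}-2\int_{s_i}^{t_i}\int\ip{\nabla^2\varphi}{\nabla^2v^l}d\nu'_t\,dt.
\]
For small $r_0$, the Gaussian bounds show that $\nu'_{s_i}/\nu_{x;s_i}$ is bounded, so the first term tends to zero. So does the second, because $2\iint|\nabla^2\varphi|^2\le\int|\nabla b|^2d\nu'_{s_i}$ is bounded as in \eqref{eq.hardy}, while
\[
2\iint|\nabla^2v^l|^2=\int|\nabla v^l|^2d\nu'_{s_i}-|\nabla v^l|^2(y',t_i)\to0.
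\]

Thus, on bounded subsets of $\{\mathfrak n\ge-\eps_n\}$, the derivative of $\mathfrak n$ along an integral curve of $\nabla v^l(\cdot,t_i)$ is $o(1)$ wherever it exists. Fix $D'$. For $a\in[-D',D']^k$, start at $y_i$ and follow $\nabla v^1,\dots,\nabla v^k$ in turn, for the times $a_1,\dots,a_k$. For large $i$, these curves stay in a bounded subset of $\{\mathfrak n>-\eps_n\}$. Their endpoints $\gamma(a)$ depend continuously on $a$ and satisfy $v(\gamma(a),t_i)=v(y_i,t_i)+a+o(1)$.

By \eqref{eq.shift}, the continuous map $a\mapsto v(\gamma(a),0)-v(y_i,t_i)$ moves points by at most $C(n,A)+1$. If $D'$ is large, Brouwer's theorem shows that its image contains the unit ball.
\end{proof}

\section{Decomposition of Necks}\label{sec.neck}

We now follow a cylindrical sequence through an unbounded number of scales. For a dyadic subcube $Q$ of $Q_0=[-\frac12,\frac12)^k$, we write $r_Q$ for its side length and $c_Q$ for its center. Put $C_0=8L(\sqrt n+1)$.

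\begin{proposition}[Neck Decomposition]\label{prop.neck}
Consider a cylindrical sequence with rank $k\ge1$, entropy $\eta$ and chart $v$. Suppose that some pairs $(z,r)\in B(x_i,C_0)\times(0,1]$ are declared \emph{heavy}, subject to two conditions.
\begin{enumerate}[a)]
\item For each large $i$, the radii of the heavy pairs are bounded away from zero.
\item If $(z_i,r_i)$ are heavy along a subsequence, then every convergent subsequence of the rescaled models $(M_i,r_i^{-2}g_i(r_i^2t),z_i)$ is cylindrical, with entropy $\eta$ and rank at most $k$.
\end{enumerate}
Then for large $i$, there are a finite partition $\mathcal Q_i$ of $Q_0$ into dyadic cubes and points $z_Q\in B(x_i,C_0)$ with $|v(z_Q)-c_Q|\le r_Q/8$, such that the following hold.
\begin{enumerate}[i)]
\item If the closures of $Q,Q'\in\mathcal Q_i$ meet and $r_{Q'}\le r_Q$, then $z_{Q'}\in B(z_Q,C_0r_Q)$.
\item If $y\in B(x_i,1)$ and $v(y)\in Q\in\mathcal Q_i$, then $y\in B(z_Q,C_0r_Q)$.
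\item The total volume of the cubes $Q\in\mathcal Q_i$ for which $(z_Q,r_Q)$ is heavy tends to zero.
\item For $Q\in\mathcal Q_i\setminus\{Q_0\}$, the number $2r_Q$ is the radius of a heavy pair.
\end{enumerate}
\end{proposition}

The proof compares $v$, at each scale, with linear combinations of potentials. Given $r>0$ and points $y_0,\dots,y_k$, we write $J_r=[-2r^2,-r^2/16]$ and
\begin{equation}\label{eq.psi}
\psi_\lambda=\frac{2\tau}r\sum_l\lambda_lf_{y_l}\quad\text{for }\sum_l\lambda_l=0,\qquad p(t)=\tau^2\sum_l\int|S_{y_l}|^2d\nu_{y_l}.
\end{equation}
We need errors that are \emph{linear} in $p$. To obtain them, we use a weight which decays slightly faster than all the kernels involved.

\begin{lemma}[Energy Inequality]\label{lem.energy}
There are $\alpha_0>0$ and $C_1$, depending only on $n$ and $A$, with the following property. Let $\alpha\in(0,\alpha_0]$, $y_l\in B(z,\Lambda r)$ and $d\omega=e^{-\alpha f_z}d\nu_z$. Let $v$ be a solution as in Lemma~\ref{lem.caloric}. Set $E=\int|\nabla(v-\psi_\lambda)|^2d\omega$ and $\mathcal D=\int|\nabla^2(v-\psi_\lambda)|^2d\omega$. Then on $J_r$,
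\[
\tau\int|\nabla^2\psi_\lambda|^2d\omega\le C(\alpha,\Lambda)|\lambda|^2p,\qquad E'\le-\mathcal D+\frac{C_1\alpha E+C(\alpha,\Lambda)|\lambda|^2p}\tau.
\]
\end{lemma}

\begin{proof}
Let $y$ be one of the $y_l$, and let $\beta=3\alpha/4$. By \eqref{eq.change},
\begin{equation}\label{eq.weights}
\omega\le Ce^{-\beta f_z}\nu_y\le C\nu_y,\qquad e^{-2\beta f_z}\nu_y\le C\omega,
\end{equation}
with $C=C(\alpha,\Lambda)$. Since $\nabla^2\psi_\lambda=\frac{2\tau}r\sum\lambda_lS_{y_l}$, the first inequality follows.

The density $m$ of $\omega$ satisfies $-\Box^*m=\alpha\big((1+\alpha)|\nabla f_z|^2+R-\frac n{2\tau}\big)m$. With $\varphi=v-\psi_\lambda$, Bochner's formula, \eqref{eq.identities} and an integration by parts give
\begin{align*}
E'={}&-2\mathcal D+\alpha\int\Big((1+\alpha)|\nabla f_z|^2+R-\frac n{2\tau}\Big)|\nabla\varphi|^2d\omega\\
&+\frac{8\tau}r\sum_l\lambda_l\int\Big(S_{y_l}\big(\nabla\varphi,(1+\alpha)\nabla f_z-\nabla f_{y_l}\big)-\ip{S_{y_l}}{\nabla^2\varphi}\Big)d\omega.
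\end{align*}
By \eqref{eq.hardy}, the second term is at most $C(n,A)\alpha(\mathcal D+E/\tau)$.

We claim that each integral in the last line is at most $C\|S_y\|_{L^2(\nu_y)}(\mathcal D+E/\tau)^{1/2}$. For the terms without $\nabla f_y$, this follows from $\omega\le C\nu_y$ and \eqref{eq.hardy}. For the remaining term, put $\phi=e^{-\beta f_z}|\nabla\varphi|$. Then \eqref{eq.weights} and \eqref{eq.hardy} for $\nu_y$ give
\[
\int|S_y||\nabla\varphi||\nabla f_y|\,d\omega\le C\int|S_y|\,\phi\,|\nabla f_y|\,d\nu_y\le C\|S_y\|_{L^2(\nu_y)}\Big(\int\big(|\nabla\phi|^2+\phi^2/\tau\big)d\nu_y\Big)^{1/2}.
\]
By the last inequality in \eqref{eq.weights} and by \eqref{eq.hardy} for $\omega$, the final integral is at most $C(\mathcal D+E/\tau)$. Young's inequality now proves the lemma.

On a shrinker, one first runs this computation with the weight $\chi^2\omega$. The additional errors are bounded by a multiple of the integral of $|\nabla\varphi|^2d\omega$ over the support of the derivatives of $\chi$, and so tend to zero. It follows that all terms above are integrable and that $E$ is absolutely continuous.
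\end{proof}

Assume the hypotheses of Proposition~\ref{prop.neck}. A heavy pair $(z,r)$ is called \emph{$\kappa$-regular} if
\begin{equation}\label{eq.regular}
\int_{-1}^{-r^2/4}\int|\nabla^2v|^2d\nu_z\,dt\le\kappa.
\end{equation}

\begin{lemma}[Regular Pairs]\label{lem.pairs}
Given $\Lambda\ge1$ and $c_*>0$, there are $\kappa,\gamma\in(0,1)$ such that the following hold for large $i$, for every $\kappa$-regular pair $(z,r)$ and $B=B(z,\Lambda r)$.
\begin{enumerate}[i)]
\item For $y,y'\in B$, we have $L^{-1}\delta(y,y')-\frac r{16}\le|v(y)-v(y')|\le L\delta(y,y')+\frac r{16}$. Every point of $\R^k$ within $\Lambda r/2L$ of $v(z)$ is within $r/16$ of $v(B)$.
\item If $z',y_0,\dots,y_k\in B$ and the points $v(y_l)$ span a simplex of volume at least $c_*r^k$, then $\int|\nabla\psi_\lambda|^2e^{-f_{z'}}d\nu_{z'}\ge\gamma|\lambda|^2$ at all times in $J_r$.
\item Let $z'\in B$. For all $t\in J_r$ outside a set of measure $r^2/16$, every $(k+1)$-dimensional space of vector fields in $L^2(\nu_{z'})$ contains some $Y\ne0$ with $\tau\int|\nabla Y|^2d\nu_{z'}\ge\gamma\int|Y|^2d\nu_{z'}$.
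\end{enumerate}
Moreover, $\N_y(r^2/16)=\eta+o(1)$, uniformly over all heavy pairs and all $y\in B$.
\end{lemma}

\begin{proof}
The last claim follows from b). For the others, take counterexamples with $i\to\infty$ and $\kappa,\gamma\to0$, and rescale so that $r=1$. A subsequence is cylindrical of rank $k'\le k$. Let $h',u'$ be its maps from Proposition~\ref{prop.spine}, with the limits of $z'$ and $y_l$ included in $P_0$.

The rescaled map $\tilde v=(v-v(z))/r$ has polynomially bounded gradient, by Lemma~\ref{lem.caloric} and \eqref{eq.monotone}. By Lemma~\ref{lem.chart} and \eqref{eq.regular}, there are good times in $[-1,-\frac14]$ at which the fields $\nabla\tilde v^l$ are almost parallel and their Gram matrix tends to the identity. By Lemma~\ref{lem.parallel}, $\nabla\tilde v-O\nabla h'\to0$ for a $k\times k'$ matrix $O$ with $OO^T=I$. Hence $k'=k$ and $O$ is orthogonal. By Lemma~\ref{lem.constant}, $\tilde v-Oh'$ tends to a constant. Integrating against $\nu_y$ gives $\tilde v(\cdot,0)\to Ou'$. So i) holds for large $i$.

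Suppose ii) fails, with $|\lambda|=1$. Then $\psi_\lambda$ tends to a constant in $L^2_\loc$. Integrating against $\nu_y$ and using Proposition~\ref{prop.spine}~ii), we see that $\sum\lambda_l|u'(y_l)-u'(y)|^2$ is independent of $y\in P_0$. Hence $\sum\lambda_lu'(y_l)=0$. As $\sum\lambda_l=0$, this contradicts the affine independence of the points $u'(y_l)$.

Suppose iii) fails. Then we can choose good times among the exceptional ones. At these times there are $k+1$ almost parallel fields which are orthonormal in $L^2(\nu_{z'})$ and whose derivatives tend to zero in $L^2(\nu_{z'})$. The Poincar\'e inequality, applied to the lengths of their linear combinations, shows that their Gram matrix tends to the identity in $L^1(\nu_{z'})$. This contradicts Lemma~\ref{lem.parallel}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.neck}]
We apply Lemma~\ref{lem.pairs} with $\Lambda=\Lambda(n,A)$ large and $c_*=c_*(n)$ small. In Steps 2 to 4, the constants $C$ may also depend on $\gamma$, but not on $i$.

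\textbf{Step 1: The tree of cubes.} Start with $Q_0$ and $z_{Q_0}=x_i$. A cube $Q$ of the tree is \emph{active} if $(z_Q,r_Q)$ is $\kappa$-regular. In that case we add its $2^k$ children $Q'$ to the tree. By Lemma~\ref{lem.pairs}~i), we can choose $z_{Q'}\in B(z_Q,\Lambda r_Q)$ with $|v(z_{Q'})-c_{Q'}|\le r_{Q'}/8$. The tree is finite by a). Let $\mathcal Q_i$ be the set of its inactive cubes. Then iv) is clear.

For active $Q$, Lemma~\ref{lem.pairs}~i) shows that
\begin{equation}\label{eq.injective}
y,y'\in B(z_Q,\Lambda r_Q),\ \ |v(y)-v(y')|\le(2\sqrt n+1)r_Q\quad\Longrightarrow\quad\delta(y,y')\le\tfrac14C_0r_Q.
\end{equation}
Summing a geometric series, the points of all descendants of $Q$ lie in $B(z_Q,\frac12C_0r_Q)$. Next, two cubes of the tree with the same side length $r$ and with touching closures have points at distance at most $\frac12C_0r$. This follows by induction on the generation: their parents coincide or touch, so \eqref{eq.injective} applies in one of the parents. These two facts give i). The same induction, along the cubes containing $v(y)$, gives ii).

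It remains to prove iii). For $a\in Q_0$, let $z(a)$ be the point of the cube of $\mathcal Q_i$ that contains $a$.

\textbf{Step 2: The total pinching is small.} For active $Q$, define
\[
\pi_Q(a)=\int_{J_{r_Q}}\tau\int|S_{z(a)}|^2d\nu_{z(a)}\,dt,\qquad\pi(Q)=\frac1{|Q|}\int_Q\pi_Q(a)\,da.
\]
Fix $a$, and let $r$ be the side length of the smallest active cube containing $a$. The intervals $J_{r_Q}$ of the active cubes $Q\ni a$ have bounded overlap. By \eqref{eq.pinchS} and the last claim of Lemma~\ref{lem.pairs},
\[
\sum_{Q\ni a}\pi_Q(a)\le C\big(\N_{z(a)}(r^2/16)-\N_{z(a)}(4)\big)=o(1),
\]
uniformly in $a$. Hence
\begin{equation}\label{eq.carleson}
\sup_{Q\text{ active}}\pi(Q)\to0,\qquad\sum_{Q\text{ active}}|Q|\,\pi(Q)\to0.
\end{equation}

At each vertex of an active cube $Q$, consider the corner subcube of side $r_Q/4$, and pick $a$ in it with $\pi_Q(a)\le4^k\pi(Q)$. The cube of $\mathcal Q_i$ containing $a$ has its center in the closure of this corner. So the coordinates of $v(z(a))-c_Q$ have the signs of the vertex, and absolute values at least $r_Q/8$. The convex hull of these $2^k$ points therefore contains a cube of side $r_Q/4$. By Carath\'eodory's theorem, $k+1$ of them span a simplex of volume at least $c_*r_Q^k$.

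We use the corresponding points $z(a)$ as $y_0,\dots,y_k$ in \eqref{eq.psi}. This defines a $k$-dimensional space $V_Q(t)$ of fields $\nabla\psi_\lambda$, and a function $p_Q$ with $\int_{J_{r_Q}}p_Q\,dt/\tau\le C\pi(Q)$.

\textbf{Step 3: The Hessian with the faster weight.} Fix $a\in Q_0$, write $z=z(a)$ and $d\omega=e^{-\alpha f_z}d\nu_z$, and let $\|\cdot\|$ be the norm of $L^2(\omega)$. By \eqref{eq.hardy}, every vector field $Y$ satisfies
\[
\tau\int|\nabla(e^{-\alpha f_z/2}Y)|^2d\nu_z\le(2+C_2\alpha^2)\tau\|\nabla Y\|^2+C_2\alpha^2\|Y\|^2,
\]
with $C_2=C_2(n,A)$. Fix $\alpha\le\alpha_0$ such that $C_2\alpha^2\le\gamma/2$ and $C_1\alpha\le\gamma/1000$. Then Lemma~\ref{lem.pairs}~iii) holds for $\omega$, with $\gamma/6$ in place of $\gamma$.

Let $Q\ni a$ be active. Call $t\in J_{r_Q}$ \emph{admissible} for $Q$ if it is not exceptional in Lemma~\ref{lem.pairs}~iii), and if $\tau\|\nabla Y\|^2\le\frac\gamma{24}\|Y\|^2$ for all $Y\in V_Q(t)$. By Lemma~\ref{lem.energy} and Lemma~\ref{lem.pairs}~ii), the second condition holds whenever $p_Q(t)$ is small. So by \eqref{eq.carleson}, for large $i$ the inadmissible times have measure at most $r_Q^2/8$. At an admissible time,
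\begin{equation}\label{eq.gap}
\tau\|\nabla Y\|^2\ge\tfrac\gamma{12}\|Y\|^2\qquad\text{for all }Y\perp V_Q(t).
\end{equation}
Indeed, for $Y\ne0$ there is a nonzero field $\theta Y+Y'$, with $\theta\in\R$ and $Y'\in V_Q(t)$, such that
\[
\tfrac\gamma6\big(\theta^2\|Y\|^2+\|Y'\|^2\big)\le\tau\|\nabla(\theta Y+Y')\|^2\le2\theta^2\tau\|\nabla Y\|^2+\tfrac\gamma{12}\|Y'\|^2.
\]
This forces $\theta\neq0$ and gives \eqref{eq.gap}.

Let $Q_0\supset\dots\supset Q_m$ be the active cubes containing $a$. Write $r_j=2^{-j}$, $\pi_j=\pi(Q_j)$, $p_j=p_{Q_j}$ and $V_j=V_{Q_j}$. For $j\le m$, choose $t_j\in[-2r_j^2,-r_j^2]$ admissible for $Q_j$, such that
\[
p_j(t_j)+p_{j-1}(t_j)\le C(\pi_j+\pi_{j-1})\quad(j\ge1),\qquad p_0(t_0)+\|\nabla^2v(\cdot,t_0)\|^2=o(1).
\]
The last choice uses Lemma~\ref{lem.chart}. Put $t_{m+1}=-r_m^2/16$.

Fix a component of $v$, still called $v$. Let $\nabla\psi_j$ be the projection of $\nabla v$ onto $V_j(t)$, and set $E_j=\|\nabla(v-\psi_j)\|^2$ and $\mathcal D_j=\|\nabla^2(v-\psi_j)\|^2$. The coefficients of $\psi_j$ are bounded, by Lemma~\ref{lem.pairs}~ii). Since $E_j$ is a minimum over the coefficients, Lemma~\ref{lem.energy} gives
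\[
E_j'\le-\mathcal D_j+(C_1\alpha E_j+Cp_j)/\tau\qquad\text{almost everywhere}.
\]
At admissible times, $\mathcal D_j\ge\gamma E_j/(12\tau)$ by \eqref{eq.gap}. The interval $[t_j,t_{j+1}]$ contains $[-r_j^2,-r_j^2/2]$. So with respect to $dt/\tau$, its admissible times have measure at least $\frac38$, while the whole interval has measure at most $\log32$. Gronwall's inequality yields
\[
E_j(t_{j+1})\le e^{-\gamma/100}E_j(t_j)+C\pi_j,\qquad\int_{t_j}^{t_{j+1}}\mathcal D_j\,dt\le C\big(E_j(t_j)+\pi_j\big).
\]

To pass from $V_{j-1}$ to $V_j$, apply \eqref{eq.gap} at time $t_j$ to the component of $\nabla\psi_{j-1}$ orthogonal to $V_j$. With the first inequality of Lemma~\ref{lem.energy}, this gives
\[
E_j(t_j)^{1/2}\le E_{j-1}(t_j)^{1/2}+C(\pi_j+\pi_{j-1})^{1/2}.
\]
Hence $E_j(t_j)\le e^{-\gamma/200}E_{j-1}(t_{j-1})+C(\pi_j+\pi_{j-1})$. Also $E_0(t_0)=o(1)$, by \eqref{eq.gap}. Summing over $j$ and over the components of $v$, we obtain, uniformly in $a$,
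\[
\int_{-1}^{-r_m^2/16}\int|\nabla^2v|^2d\omega\,dt\le C\sum_j\pi_j+o(1).
\]
For active $Q$, let $I_Q=[-r_Q^2,-r_Q^2/16]$, and let $H(Q)$ be the mean over $a\in Q$ of the integral $\int_{I_Q}\int|\nabla^2v|^2e^{-\alpha f_{z(a)}}d\nu_{z(a)}\,dt$. Integrating in $a$ and using \eqref{eq.carleson}, we arrive at
\begin{equation}\label{eq.H}
\sum_{Q\text{ active}}|Q|\,H(Q)\to0.
\end{equation}

\textbf{Step 4: Removing the weight.} Let $Q$ be active and $r=r_Q$. For integers $D\ge1$, set
\[
H_D(Q)=r^{-n}\int_{I_Q}\int_{B_{-r^2}(z_Q,Dr)}|\nabla^2v|^2\,dV_t\,dt.
\]
By \eqref{eq.gauss} and \eqref{eq.monotone}, for every $a\in Q$ we have
\begin{equation}\label{eq.annuli}
\int_{I_Q}\int|\nabla^2v|^2d\nu_{z(a)}\,dt\le C\sum_De^{-cD^2}H_D(Q).
\end{equation}
For fixed $D$, \eqref{eq.delta} and \eqref{eq.gauss} give $H_D(Q)\le C(D)H(Q)$. So $\sum_Q|Q|H_D(Q)\to0$ by \eqref{eq.H}.

\textbf{Claim.} For large $i$ and all $D$, we have $\sum_{Q\text{ active}}|Q|H_D(Q)\le Ce^{CD}$.

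Let $C_3=C_3(n,A)$ be large. Call an active cube $Q$ \emph{interior} if all dyadic cubes of side $r=r_Q$ within distance $C_3Dr$ of $Q$ are active. In that case, $B_{-r^2}(z_Q,Dr)$ is covered by the balls $B(z_{Q'},C_0r)$ of these cubes $Q'$.

To see this, move along a $g(-r^2)$-geodesic from $z_Q$ in steps of length at most $r$. Suppose that one point lies in $B(z_{Q'},C_0r)$, and let $y'$ be the next. By \eqref{eq.delta} and Lemma~\ref{lem.pairs}~i), $v(y')$ lies in a cube $Q''$ which is joined to $Q'$ by a chain of at most $C(n,A)$ touching cubes of side $r$. All of these are active, so $\delta(z_{Q'},z_{Q''})\le C(n,A)r$ by Step~1. If $\Lambda(n,A)$ was chosen large enough, then \eqref{eq.injective} for $Q'$ gives $y'\in B(z_{Q''},C_0r)$.

For interior $Q$, we thus have $H_D(Q)\le C\sum_{Q'}H(Q')$. By \eqref{eq.H}, the interior cubes contribute at most $CD^k$ to the sum.

For any active $Q$, the ball $B_{-r^2}(z_Q,Dr)$ is covered by $Ce^{CD}$ balls $B(y,Cr)$. For each of them, Lemma~\ref{lem.caloric} gives $\int_{I_Q}\int|\nabla^2v|^2d\nu_y\,dt\le CD^4$. Hence $H_D(Q)\le Ce^{CD}$. An active cube of side $r$ that is not interior lies within $CDr$ of $\partial\tilde Q$, for some $\tilde Q\in\mathcal Q_i\cup\{Q_0\}$ with $r_{\tilde Q}\ge r$. For given $\tilde Q$ and $r$, such cubes have total volume at most $CD^kr\,r_{\tilde Q}^{k-1}$. Summing over dyadic $r\le r_{\tilde Q}$ and over $\tilde Q$, the active cubes that are not interior have total volume at most $CD^k$. This proves the claim.

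By \eqref{eq.annuli}, the claim and dominated convergence in $D$,
\[
\int_{Q_0}\ \sum_{Q\ni a\text{ active}}\ \int_{I_Q}\int|\nabla^2v|^2d\nu_{z(a)}\,dt\,da\to0.
\]
Suppose that $\tilde Q\in\mathcal Q_i$ and that $(z_{\tilde Q},r_{\tilde Q})$ is heavy. Then \eqref{eq.regular} fails for this pair. By Lemma~\ref{lem.chart}, $\tilde Q\ne Q_0$ for large $i$. The intervals $I_Q$ of its ancestors cover $[-1,-r_{\tilde Q}^2/4]$, so the integrand above exceeds $\kappa$ on $\tilde Q$. This proves iii).
\end{proof}

\section{Volume Growth}\label{sec.volume}

To apply Proposition~\ref{prop.neck}, we select counterexamples with the largest possible entropy. Let $\mathcal F$ be a family of models, possibly carrying additional data, which is closed under parabolic rescaling. Let $\Theta(x,r)\ge0$ be a scale-invariant quantity. We assume that on each member of $\mathcal F$ it is bounded when $x$ and $r$ range over bounded sets.

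\begin{lemma}[Selection]\label{lem.selection}
Suppose that there are members of $\mathcal F$ with $T_i\to\infty$ and $\Theta(x_i,1)\to\infty$. Then there is a number $\eta$ with the following properties.
\begin{enumerate}[i)]
\item There is a convergent sequence in $\mathcal F$ with $\N\ge\eta$ on $Z$ and $\Theta_i:=\Theta(x_i,1)\to\infty$, such that $\Theta(y,r)\le2\Theta_i$ for all $r\le\frac12$ and $y\in B(x_i,\Lambda_i)$, where $\Lambda_i\to\infty$.
\item For every convergent sequence in $\mathcal F$, if $z_i\to z$ and $\N_z(\tau)>\eta$ for some $\tau$, then $\liminf\Theta(z_i,r)<\infty$ for some $r>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta$ be the supremum of $\limsup\N_{x_i}(\tau_i)$, taken over all sequences with $\Theta(x_i,1)\to\infty$ and all $\tau_i\to\infty$ with $\tau_i<T_i$. If ii) failed, a diagonal argument would give $r_i\to0$ with $\Theta(z_i,r_i)\to\infty$. After rescaling by $r_i$, the choice $\tau_i=\tau/r_i^2$ would contradict the definition of $\eta$.

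By another diagonal argument, the supremum is attained as a limit. Take such a sequence and put $\Lambda_i=\tau_i^{1/4}$. By \eqref{eq.lipN} and monotonicity, $\N_y(\tau)\ge\eta-o(1)$ for $y\in B(x_i,3\Lambda_i)$ and $\tau\le\tau_i$. Start with $(y,r)=(x_i,1)$. Whenever there are $y'\in B(y,\Lambda_ir)$ and $r'\le r/2$ with $\Theta(y',r')>2\Theta(y,r)$, replace $(y,r)$ by $(y',r')$. The centers stay in $B(x_i,2\Lambda_i)$, so the process stops. Rescaling at the final pair proves i).
\end{proof}

Let $k$ be the largest rank of a convergent sequence of \emph{singular} models with nonempty spine. Such sequences exist: blow up at a fixed point $x$, and use that $\N_x(\tau)$ converges as $\tau\to0$.

\begin{proposition}[Packing Estimate]\label{prop.packing}
We have $k\neq n-1$. There is a constant $C$, depending on the given flow, such that on every singular model, a $\rho$-separated subset of a ball $B(x,r)$ with $\rho\le r\le\sqrt T/C$ has at most $C(r/\rho)^k$ elements.
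\end{proposition}

\begin{proof}
We prove the bound $C(r/\rho)^m$ first for $m=k+\frac12$, and then for $m=k$. Let $\mathcal F$ consist of the singular models, each equipped with a number $\rho>0$ and a $\rho$-separated set $\Gamma$. Define
\[
\Theta(x,r)=(\rho/r)^m\,\#\big(\Gamma\cap B(x,r)\big)\quad\text{for }r\ge\rho,\qquad\Theta(x,r)=0\quad\text{for }r<\rho.
\]
If the bound fails, Lemma~\ref{lem.selection} provides $\eta$ and a sequence. Let $\mu_i$ be the counting measure of $\Gamma_i$, multiplied by $\Theta_i^{-1}\rho_i^m$. By doubling, $\rho_i\to0$. Moreover,
\begin{equation}\label{eq.frostman}
\mu_i(B(x_i,1))=1,\qquad\mu_i(B(y,r))\le2r^m\quad\text{for }y\in B(x_i,\Lambda_i),\ \rho_i\le r\le\tfrac12.
\end{equation}
A subsequence converges to a nonzero measure $\mu$ on $Z$ with $\mu(B(y,r))\le2r^m$ for $r<\frac12$. By Lemma~\ref{lem.selection}~ii), $\mu$ vanishes near every point $z$ with $\N_z\not\equiv\eta$. Hence the spine is nonempty and supports $\mu$, and the entropy is $\eta$. By Proposition~\ref{prop.spine}~ii), the rank is at least $m$.

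For $m=k+\frac12$, this contradicts the definition of $k$. So the bound holds with this exponent, and every limit $Z$ of singular models has vanishing $(k+1)$-dimensional measure. By Corollary~\ref{cor.dichotomy}, \emph{every sequence of singular models of rank $k$ is cylindrical}. Lemma~\ref{lem.parallel} then gives $k\ne n-1$. If $k=0$, the connected space $(M,\delta)$ has dimension less than one. Thus $\delta\equiv0$, and the proof is complete in this case.

Now let $m=k\ge1$. The sequence above has rank $k$, so it is cylindrical. Move its base point to a point $x$ of the support of $\mu$. Fix $\sigma>0$, and call $(z,r)$ heavy if
\[
r\ge\rho_i\qquad\text{and}\qquad\mu_i(B(z,C_0r))\ge\sigma r^k.
\]
Condition a) of Proposition~\ref{prop.neck} is clear. For heavy pairs $(z_i,r_i)$, doubling and $\Theta_i\to\infty$ force $\rho_i/r_i\to0$. On the rescaled models, the measures $r_i^{-k}\mu_i$ satisfy the upper bound in \eqref{eq.frostman} and have a nonzero limit. The argument above therefore applies to them and gives b).

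Consider the resulting partition $\mathcal Q_i$. If $(z_Q,r_Q)$ is not heavy, then $\mu_i(B(z_Q,C_0r_Q))\le\sigma|Q|$ for large $i$. For $r_Q\ge\rho_i$, this holds by definition. Otherwise $\rho_i/2\le r_Q<\rho_i$ by iv), and the ball has measure at most $C\Theta_i^{-1}|Q|$. By iii) and \eqref{eq.frostman}, the balls of the heavy cubes have total measure $o(1)$.

For large $i$, the chart $v$ maps $B(x_i,1/4L)$ into $Q_0$. So ii) gives $\mu_i(B(x_i,1/4L))\le\sigma+o(1)$. As $\sigma$ is arbitrary, $\mu$ vanishes near $x$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm.volume} and~\ref{thm.closed}]
We work on the singular model with $\lambda=1$. Apply Lemma~\ref{lem.chart} to a sequence of rank $k$ and fix one large $i$. Undoing the rescaling, we obtain a $\delta$-Lipschitz map from a relatively compact set $U_0\subseteq M$ onto a ball of $\R^k$. Hence, for all small $\rho$, the set $U_0$ contains a $\rho$-separated set with at least $c\rho^{-k}$ elements.

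By \eqref{eq.delta}, we have $B(y,\rho)\subseteq B_{-\rho^2}(y,C\rho)$ and $B_{-\rho^2}(y,\rho)\subseteq B(y,C\rho)$. Combining this with Theorem~\ref{thm.facts}~v) and Proposition~\ref{prop.packing}, we find for every sufficiently large compact set $U$ and all small $\rho$ that
\begin{equation}\label{eq.volumeU}
c\rho^{n-k}\le\Vol_{g(-\rho^2)}(U)\le C(U)\rho^{n-k}.
\end{equation}
In the closed case, $U=M$ gives Theorem~\ref{thm.closed}.

On a non-compact shrinker, $\delta$ is unbounded by \eqref{eq.delta}, so $k\ge1$. The function $\hat f=|t|\Psi_t^*f$ satisfies $\partial_t\hat f=-|t|R\in[-A,0]$. Thus for $t\in[-1,0)$,
\[
\{f\le D\}\subseteq\{\hat f(\cdot,t)\le D\}\subseteq\{f\le D+A\}.
\]
For $t=-\rho^2$, the $g(t)$-volume of the middle set is $\rho^n\Vol_g\{f\le D\rho^{-2}\}$. Fixing $D$ large, \eqref{eq.volumeU} shows that $\Vol_g\{f\le D\rho^{-2}\}$ is comparable to $\rho^{-k}$. Since $f$ is asymptotic to $d^2(p,\cdot)/4$, Theorem~\ref{thm.volume} follows.
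\end{proof}

\section{The Asymptotic Cone}\label{sec.cone}

We now consider a shrinker. The missing ingredient for Theorem~\ref{thm.cone} is a converse to \eqref{eq.monotone}. Its proof follows that of Proposition~\ref{prop.packing}, with a distance function in place of the measure $\mu$.

\begin{proposition}[Expansion of Distances]\label{prop.distance}
For the flow induced by a shrinker with bounded scalar curvature, there is a constant $C$ such that
\begin{equation}\label{eq.expansion}
d_t(x,y)\le C\big(d_s(x,y)+\sqrt{t-s}\big)\qquad\text{for all }x,y\in M\text{ and }s<t<0.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal F$ be the family of smooth models. Each of them has a Riemannian distance $d_0$ at its final time. By \eqref{eq.delta}, it suffices to show that
\[
\Theta(x,r)=r^{-1}\sup\{d_0(x,y):y\in B(x,r)\}
\]
is uniformly bounded on $\mathcal F$. On a fixed smooth model, $g(-r^2)\to g(0)$ locally uniformly. So \eqref{eq.delta} shows that on each bounded set,
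\begin{equation}\label{eq.smallscale}
\Theta(x,r)\le C(n,A)\qquad\text{for all sufficiently small }r.
\end{equation}
In particular, $\Theta$ has the boundedness property required in Lemma~\ref{lem.selection}. Suppose that $\Theta$ is not uniformly bounded, and let $\eta$ be given by that lemma.

Call a convergent sequence in $\mathcal F$, together with functions $F_i:M_i\to\R$, \emph{critical} if it satisfies the following conditions.
\begin{enumerate}[1)]
\item $\N\ge\eta$ on $Z$.
\item On every bounded set and for large $i$, $|F_i(y)-F_i(z)|\le2\delta(y,z)$ whenever $\delta(y,z)\le\frac12$.
\item The Lipschitz constant of $F_i$ with respect to $d_0$ tends to zero.
\item The $F_i$ converge locally uniformly to a non-constant function $F$ on $Z$.
\end{enumerate}
The sequence of Lemma~\ref{lem.selection}~i), with $F_i=\Theta_i^{-1}d_0(x_i,\cdot)$, has a critical subsequence. Here the $F_i$ are locally bounded by 2), since by \eqref{eq.delta} bounded points are joined by $\frac12$-chains with boundedly many steps.

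For a critical sequence, 3) and Lemma~\ref{lem.selection}~ii) show that $F$ is locally constant near every $z$ with $\N_z\not\equiv\eta$. As $Z$ is connected and $F$ is not constant, the spine is nonempty and the entropy is $\eta$. By Corollary~\ref{cor.dichotomy}, the sequence is cylindrical. Its rank is positive, since $Z$ is not a point.

Choose a critical sequence of maximal rank, and move its base point to a point near which $F$ is not constant. Fix $\sigma>0$, and call $(z,r)$ heavy if the oscillation of $F_i$ on $B(z,C_0r)$ is at least $\sigma r$. Condition a) of Proposition~\ref{prop.neck} follows from 3) and \eqref{eq.smallscale}. Rescaling at heavy pairs, with the functions $r_i^{-1}(F_i-F_i(z_i))$, again produces critical sequences. So b) holds as well.

Let $a,a'$ be interior points of $Q_0$ that differ in only one coordinate. By iii) and Fubini's theorem, there are parallel segments $[a_i,a_i']\to[a,a']$ such that the heavy cubes of $\mathcal Q_i$ meeting $[a_i,a_i']$ have total side length $o(1)$. Let $Q^1,\dots,Q^m$ be all the cubes of $\mathcal Q_i$ meeting this segment, in order. Their side lengths add up to at most $1$.

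The oscillation of $F_i$ on $B(z_Q,C_0r_Q)$ is at most $\sigma r_Q$ if $Q$ is not heavy. If $Q$ is heavy, then $r_Q=o(1)$, and the oscillation is at most $4C_0r_Q$ by 2). Therefore i) gives
\[
|F_i(z_{Q^1})-F_i(z_{Q^m})|\le2\sigma+o(1).
\]

Along a subsequence, $z_{Q^1}\to z_*$ and $r_{Q^1}\to r_*$. Then $|u(z_*)-a|\le(\sqrt n+1)r_*$, so $\delta(z_*,u^{-1}(a))\le C_0r_*/8$. If $r_*=0$, then $z_*=u^{-1}(a)$. If $r_*>0$, then $Q^1$ is not heavy for large $i$. In both cases, $|F(z_*)-F(u^{-1}(a))|\le\sigma$. The same applies at $a'$, and hence
\[
|F(u^{-1}(a))-F(u^{-1}(a'))|\le4\sigma.
\]
Since $\sigma$ is arbitrary, $F\circ u^{-1}$ is constant in the interior of $Q_0$. This contradicts the choice of the base point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.cone}]
By \eqref{eq.monotone} and \eqref{eq.expansion}, $d_t(x,y)$ has a finite limit $d(x,y)$ as $t\nearrow0$. For $s<t<0$, we have
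\[
|d_t(x,y)-d_t(x',y')|\le C\big(d_s(x,x')+d_s(y,y')+\sqrt{|s|}\big).
\]
So $d$ is continuous and the convergence is locally uniform. By \eqref{eq.monotone}, the balls $B_t(p,D)$, $t\in[-1,0)$, lie in a fixed compact set, and so does the corresponding ball of $d$. Hence $X=M/\{d=0\}$ is proper, and $(M,d_t,p)$ converges to $(X,d,o)$, where $o$ is the class of $p$. As a limit of length spaces, $X$ is a length space. Since $\Psi_t$ fixes $p$, the space $(M,g(t),p)$ is isometric to $(M,|t|g,p)$. This proves the convergence, and it shows that $(X,o)$ is invariant under rescaling.

Let $\delta$ be the pseudometric of the singular model. By \eqref{eq.delta}, $\delta\le d$. Conversely, if $\delta(x,y)\le r$, then $d(x,y)\le C(d_{-r^2}(x,y)+r)\le Cr$. So $d$ and $\delta$ are bi-Lipschitz equivalent. By Proposition~\ref{prop.packing}, balls in $X$ have finite $k$-dimensional measure. The set $U_0$ from the proof of Theorem~\ref{thm.volume} has positive $k$-dimensional measure. By scale invariance, so does the unit ball around $o$.
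\end{proof}

\begin{remark}
All exponents allowed in Theorem~\ref{thm.closed} occur at singular times: take $S^{n-k}\times T^k$ for $k\le n-2$, and a neckpinch for $k=n\ge3$. Our argument does not decide whether $r^{-k}\Vol B_g(p,r)$ converges as $r\to\infty$. It also says nothing about shrinkers with unbounded scalar curvature, because Lemma~\ref{lem.center} is needed along every worldline.
\end{remark}

\end{document}
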